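\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bit}{Bit}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title[Irrationality in arbitrary characteristic]{Irrationality of quartic double solids and Gushel--Mukai threefolds in arbitrary characteristic}
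\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14J45, 14K30, 14G17}
\keywords{Bitangent surface, quartic double solid, Gushel--Mukai threefold, theta divisor}

\begin{document}

\begin{abstract}
We prove that every smooth quartic double solid and every smooth ordinary Gushel--Mukai threefold is irrational, over any field, including fields of characteristic $2$. The proof follows singular points of the theta divisor of the intermediate Jacobian under reduction modulo $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{quartic double solid} is a hypersurface $V$ in $\bbP(1,1,1,1,2)$ with equation $w^2+Qw+F=0$, where $Q$ and $F$ are forms of degrees $2$ and $4$ on $\bbP^3$. In characteristic different from $2$, it is the double cover of $\bbP^3$ branched along a quartic surface $X$, and its surface of lines is a double cover of the bitangent surface $\Bit(X)$. Dolgachev and Kond\=o \cite{DK} studied $\Bit(X)$ in arbitrary characteristic. Over $\bbC$, a main reason for studying this surface was the rationality problem for $V$. Building on the work of Welters \cite{We} on lines, Voisin \cite{Vo} proved that every smooth complex quartic double solid is irrational.

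An \emph{ordinary Gushel--Mukai threefold} is a section of $\Gr(2,5)\subset\bbP^9$ by two hyperplanes and a quadric. Like a quartic double solid, it has an intermediate Jacobian of dimension $10$. Beauville \cite{Be} showed by the method of Clemens and Griffiths \cite{CG} that a general complex one is irrational. The irrationality of all smooth complex ones was obtained only recently, by means of quantum cohomology; see \cite{At}.

Less is known in characteristic $p>0$. Smooth cubic threefolds are irrational by Murre \cite{Mu} for $p\ne2$ and by Ciurca \cite{Ci} for $p=2$; see also \cite{Be} for intersections of three quadrics with $p\neq 2$, and \cite{KaT} for threefolds of genus $8$. These results rest on conic bundle structures, which are not available for our two families. We prove the following.

\begin{theorem}\label{main}
Over an arbitrary field, no smooth quartic double solid and no smooth ordinary Gushel--Mukai threefold is rational.
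\end{theorem}

We lift the threefold to characteristic $0$ and show that the reduction of its intermediate Jacobian is not a product of Jacobians of curves. This does not follow from the same statement over $\bbC$, since being a product of Jacobians is a closed condition.

In both families, the threefold can be given inside a fourfold by an equation
\begin{equation}\label{fg}
f_1g_1+f_2g_2+f_3g_3=0,
\end{equation}
where the $f_i,g_i$ restrict to anticanonical sections. Such an equation gives a singular point of the theta divisor, at which the quadratic term is a multiple of the quadratic form \eqref{fg}. We arrange that this form has rank at least $5$, while on a Jacobian the rank is at most $4$. The main difficulty is that the multiple could vanish modulo $p$.

For double solids, the singular points were found by Voisin, and we overcome the difficulty by means of the surface of lines. For Gushel--Mukai threefolds, we construct the singular points by a degree computation on a pencil, and we prove by degeneration that the multiple is a unit at every prime (Theorem~\ref{GM}). In particular, the criterion of Clemens and Griffiths applies to every smooth complex ordinary Gushel--Mukai threefold. To our knowledge, this was known only for a general one; see \cite{Zh}.

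Analogous singular points on divisors of bidegree $(2,2)$ in $\bbP^2\times\bbP^2$ were found by Iliev \cite{Il} using Prym varieties. The quadrics of rank $6$ through a Gushel--Mukai threefold are related to its intermediate Jacobian in \cite{DeK}. The idea that a characteristic cohomology class selects a theta divisor is due to Witten \cite{Wi} and Hopkins--Singer \cite{HS}. Our degeneration is modeled on the one used by Clemens \cite{Cl} for double solids.

The paper is organized as follows. Section~\ref{s2} treats the reduction of intermediate Jacobians. In Section~\ref{s3}, we prove Theorem~\ref{main} for double solids. Section~\ref{s4} contains the degree computation. Sections~\ref{s5}--\ref{s7} are devoted to Gushel--Mukai threefolds.

A birational map is defined over a finitely generated ring and can be specialized at a general closed point. So it is enough to prove Theorem~\ref{main} over $k=\overline{\mathbb F}_p$, for every prime $p$. We write $W$ for the ring of Witt vectors of $k$ and $K$ for its field of fractions, and we fix an isomorphism $\overline K\cong\bbC$.

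\section{Generalities on intermediate Jacobians}\label{s2}

Let $\cV$ be a smooth projective $W$-scheme whose special fiber $V$ is a Fano threefold. The intermediate Jacobian of $\cV_K$ and its Abel--Jacobi maps are defined over $K$, and the same holds in families \cite{ACV1,ACV2}. By the N\'eron--Ogg--Shafarevich criterion, it extends to a principally polarized abelian scheme $J$ over $W$.

\begin{proposition}\label{reduction}
The cotangent space of $J$ at the origin is $H^1(\cV,\Omega^2_{\cV/W})$, and that of $J_k$ is $H^1(V,\Omega^2_V)$. If $V$ is rational, then $J_k$ is a product of Jacobians of curves as a principally polarized abelian variety.
\end{proposition}

\begin{proof}
By \cite{KT}, the crystalline cohomology of a smooth Fano threefold is torsion-free, and its Hodge--de Rham spectral sequence degenerates. (For rational $V$, which is all that Theorem~\ref{main} requires, both properties are inherited from the threefold $Y$ below.) Hence, the Hodge cohomology of $\cV$ is free and commutes with reduction.

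Some family of cycles, parameterized by a curve, defines a surjection of the Jacobian of this curve onto $J_K$. Splitting it up to isogeny, we see that the canonical isomorphism $H^1(J_K)(-1)\cong H^3(\cV_K)$ is induced by a correspondence over $K$ with rational coefficients. It is an isomorphism with $\bbZ_\ell$-coefficients for all $\ell$, including $\ell=p$.

When crystalline cohomology is torsion-free, the lattice $H^i_{\rm crys}$ in $H^i_{\rm crys}[1/p]$ is functorially determined by the Galois module $H^i_{\text{\'et}}(\,\cdot\,,\bbZ_p)$; see \cite[Theorem 1.1(iii)]{BMS}. We apply this to $H^3(\cV)$ and to the summand $H^1(J)\otimes H^2(\bbP^1)$ of $H^3(J\times\bbP^1)$. The crystalline comparison is compatible with correspondences, so we get an isomorphism
$$H^1_{\rm dR}(J/W)=H^1_{\rm crys}(J_k)\cong H^3_{\rm crys}(V)=H^3_{\rm dR}(\cV/W).$$
The Hodge filtrations agree over $K$ and are saturated. This proves the first assertion.

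Suppose $V$ is rational. By \cite{Ab}, there is a birational morphism $Y\to V$, where $Y$ is obtained from $\bbP^3$ by blowing up points and smooth curves $C_i$. The composition
$$H^1(J_k)(-1)\cong H^3(V)\longrightarrow H^3(Y)=\bigoplus H^1(C_i)(-1)$$
is induced by a correspondence, and hence by an element $\psi$ of $\Hom(J_k,\prod J(C_i))\otimes\bbQ$. It is integral in $\ell$-adic cohomology for $\ell\ne p$ and in crystalline cohomology, so $\psi$ is a homomorphism. It respects cup products, so it pulls back the product polarization to the principal polarization of $J_k$. Thus, $J_k$ is a direct factor of $\prod J(C_i)$. Since the decomposition into indecomposable factors is unique, it is a product of some of the $J(C_i)$.
\end{proof}

The \emph{rank} of a quadratic form is the least number of linear forms in terms of which it can be written. The next lemma combines the Riemann--Kempf theorem \cite{Ke} and Martens' theorem, which hold in all characteristics (see \cite{SD} for the latter).

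\begin{lemma}\label{kempf}
At a singular point of the theta divisor of a product of Jacobians, the quadratic term of a local equation has rank at most $4$.

For a curve $C$ of genus $g$, the points of multiplicity at least $m$ on the theta divisor form a set of dimension at most $g+1-2m$. If $m\ge2$ and this dimension is attained, then $C$ is hyperelliptic, and the set is a translate of the image $W_{g+1-2m}$ of the symmetric power of $C$.
\end{lemma}

Let $\cH$ be a connected open subscheme of the Hilbert scheme of $\cV$, smooth over $W$, that parameterizes local complete intersection curves. After the choice of a $W$-point, the Abel--Jacobi map extends to $\AJ\colon\cH\to J$ by the N\'eron property. We have $\Omega^2_V=T_V\otimes K_V$, and the codifferential of $\AJ$ at a curve $\Gamma$ is the natural map
\begin{equation}\label{dAJ}
H^1(V,T_V\otimes K_V)\longrightarrow H^1(\Gamma,N_{\Gamma/V}\otimes K_V)=H^0(\Gamma,N_{\Gamma/V})^\vee.
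\end{equation}
This is standard over $\bbC$, see \cite{We}, and it extends to $W$ and $k$ by Proposition~\ref{reduction}.

\begin{lemma}\label{conormal}
Suppose $V$ is given in a smooth fourfold $M$ by \eqref{fg}, where the $f_i,g_i$ are sections of a line bundle $L$ with $L|_V=K_V^{-1}$. Suppose $\Gamma=\{f_1=f_2=f_3=0\}$ is a smooth connected curve and the $f_i$ span $H^0(V,I_\Gamma\otimes L)$. Let
$$\partial\colon H^0(V,L)=H^0(V,N_{V/M}\otimes K_V)\longrightarrow H^1(V,T_V\otimes K_V)$$
be the connecting map. Then, the composition of $\partial$ with \eqref{dAJ} has kernel $\la f_1,f_2,f_3,g_1,g_2,g_3\ra$.
\end{lemma}

\begin{proof}
The composition is the restriction to $\Gamma$ followed by the connecting map of
$$0\longrightarrow N_{\Gamma/V}\otimes K_V\longrightarrow\cO_\Gamma^{3}\xrightarrow{(g_1,g_2,g_3)}L|_\Gamma\longrightarrow0.\qedhere$$
\end{proof}

\section{Quartic double solids}\label{s3}

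Let $V$ be a smooth quartic double solid over $k$, with equation $G=w^2+Qw+F$ and projection $\pi\colon V\to\bbP^3$. Let $U$ be the $11$-dimensional space of weighted forms of degree $2$. The element $G_w=2w+Q$ of $U$ is non-zero. Otherwise, $p=2$, and $V$ would be singular over the zeros of $dF$, which exist since $c_3(\Omega^1_{\bbP^3}(4))=20$. The Euler sequence shows that $\partial$ induces an isomorphism
$$U/\la G_w\ra\cong H^1(V,\Omega_V^2).$$

A \emph{line} on $V$ is a curve mapped isomorphically onto a line in $\bbP^3$. Let $\Phi$ be the Hilbert scheme of lines. For a general complex $V$, it is an irreducible surface, the lines cover $V$, and $\AJ_*[\Phi]$ is a positive multiple of $\theta^8$, where $\theta$ is the class of the polarization; see \cite{We}.

\begin{proposition}\label{lines}
The scheme $\Phi$ is an irreducible normal surface. For all but finitely many lines $\ell$, the normal bundle $N_\ell$ is $\cO^2$ or $\cO(1)\oplus\cO(-1)$. The scheme of lines of any lift of $V$ is flat over $W$.
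\end{proposition}

\begin{proof}
The bundle $N_\ell$ is the kernel of a surjection $\cO(1)^2\oplus\cO(2)\to\cO(4)$ whose last entry is $G_w$. So it has the stated form unless $G_w$ vanishes on $\ell$. If $p\ne2$, such lines lie on the smooth branch quartic, and there are finitely many of them.

Let $p=2$, and suppose there is an irreducible curve of such lines. Their images sweep a component $\Sigma$ of $\{Q=0\}$. On each of them, $F$ is a square, so $dF$ restricts to zero. If $\Sigma$ is a quadric cone, then both $dQ$ and $dF$ vanish at the vertex, and $V$ is singular.

If $\Sigma$ is smooth, we claim that $dF|_\Sigma$ vanishes along a curve. On a quadric, it is a section of $\cO(2,4)\oplus\cO(4,2)$ with one component zero. On a plane, it vanishes wherever two of the lines meet. This proves the claim unless the lines form a pencil, say through $x=y=0$, and then $dF|_\Sigma$ is the product of $x\,dy-y\,dx$ with a quadratic form. Over the curve of zeros, $dG$ is a section of the ample line bundle $\pi^*(N^\vee_{\Sigma}(4))$. It has a zero, and $V$ is again singular.

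Now, $\Phi$ is the zero scheme of a section of a bundle of rank $5$ on the smooth $7$-dimensional variety of lines in the weighted projective space. It is smooth of dimension $2$ outside a finite set. Hence, it is a normal local complete intersection surface, and it is the special fiber of a flat family for any lift. A general lift shows that $\Phi$ is connected, and therefore irreducible.
\end{proof}

\begin{remark}
It follows that $\Bit(X)$ is irreducible for every smooth quartic surface $X$ if $p\ne2$. This includes quartics containing lines, contrary to a statement in the introduction of \cite{DK}.
\end{remark}

Choose general lines $\ell_1,\ell_2$ and general points $x_i\in\ell_i$. Let $e$ be the pre-image of the line joining $\pi(x_1)$ and $\pi(x_2)$, and put $\Gamma_0=e\cup\ell_1\cup\ell_2$. These curves form an irreducible family.

\begin{lemma}\label{quartics}
We have $H^1(N_{\Gamma_0})=0$. A general deformation $\Gamma$ of $\Gamma_0$ is a smooth curve $\{f_1=f_2=f_3=0\}$, where $G=\sum f_ig_i$ and the six elements $f_i,g_i\in U$ are linearly independent.
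\end{lemma}

\begin{proof}
By specialization, the lines cover $V$. They do not all pass through one point, since $h^0(N_\ell(-1))\le1$ for a general $\ell$. So the lines $\pi(\ell_i)$ are skew, and $e$ is the pre-image of a general line. The differential of $\pi$ has rank at least $2$ everywhere, and rank $3$ outside a surface. A dimension count now shows that $e$ is a smooth elliptic curve.

As $x_2$ varies, the tangent to $e$ at $x_1$ runs through general normal directions of $\ell_1$, and symmetrically. Thus, $N_{\Gamma_0}|_{\ell_i}=\cO(1)\oplus\cO$, and $H^1(N_{\Gamma_0}|_{\ell_i}(-x_i))=0$. Also, $N_e=\cO_e(1)^2$ has no $H^1$. Hence, $H^1(N_{\Gamma_0})=0$, and both nodes can be smoothed.

The curve $\Gamma$ has genus $1$ and degree $4$, and its image spans $\bbP^3$. So $\pi$ embeds it as an intersection of two quadrics $f_1,f_2$, and $w$ agrees on it with a quadratic form $\sigma$. With $f_3=w-\sigma$, we get $G=\sum f_ig_i$. Since $H^1(N_\Gamma)=0$, the map
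$$(g_1,g_2,g_3)\colon H^0(\cO_\Gamma(2))^3\longrightarrow H^0(\cO_\Gamma(4))$$
is onto. Two sections generate a subspace of dimension at most $15<16$. So the $g_i$ are independent modulo the $f_i$.
\end{proof}

Put $\Lambda_\Gamma=\la f_i,g_i\ra\subset U$ and $q_\Gamma=\sum f_ig_i\in\Sym^2U$. They depend only on $\Gamma$, since the relations between the $f_i$ are the Koszul ones. We regard $q_\Gamma$ as a quadratic form on the tangent space $(U/\la G_w\ra)^\vee$. It has rank $5$ in every characteristic. Indeed, it comes from the restriction of $\sum x_iy_i$ to the polar hyperplane of the vector $(\partial_wf,\partial_wg)\in k^6$. The value of $\sum x_iy_i$ at this vector is the coefficient $1$ of $w^2$, so the restriction defines a smooth quadric in $\bbP^4$.

We use the following theorem of Voisin \cite{Vo}; see also \cite{Cl,De}.

\begin{theorem}\label{voisin}
Let $V$ be a general complex quartic double solid, branched along $X$. A translate of the theta divisor is singular along the Abel--Jacobi image of the family of elliptic quartics on $V$. The tangent cone at a general point of this image is a quadric containing the image of $X$ under the second Veronese embedding.
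\end{theorem}

This quadric is $q_\Gamma$. In fact, its vertex contains the tangent space of the Abel--Jacobi image, so its equation lies in $\Sym^2(\Lambda_\Gamma/\la G_w\ra)$ by Lemma~\ref{conormal}. This space injects into the space of quartic forms, since five general quadrics map $\bbP^3$ onto an octic hypersurface. Both quadrics map to multiples of the equation of $X$.

\begin{theorem}\label{solid}
A smooth quartic double solid over $k$ has a lift for which $J_k$ is not a product of Jacobians. In particular, it is irrational.
\end{theorem}

\begin{proof}
Lift the $f_i,g_i$ of Lemma~\ref{quartics} to forms over $W$ with algebraically independent coefficients. This defines a lift $\cV$ to which Theorem~\ref{voisin} applies. Let $\cH$ be a connected smooth open subscheme of its Hilbert scheme whose special fiber $\cH_k$ is irreducible and contains $\Gamma$ and a general $\Gamma_0$. Let $Z$ be the closure of $\AJ(\cH_k)$. It has three properties.

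(a) \emph{The dimension of $Z$ is $5$, and its tangent space at a general point $\AJ(\Gamma)$ is $\Lambda_\Gamma^\perp$.} Indeed, $\dim\cH_k=8$, and $d\AJ$ has image $\Lambda_\Gamma^\perp$ by Lemma~\ref{conormal}. Also, $\AJ$ is constant on the rational $3$-dimensional family of curves given by a ruling of $\sum x_iy_i=0$.

(b) \emph{The image of $Z$ in any quotient $A$ of $J_k$ has dimension at least $\min(4,\dim A)$.} Indeed, $\Gamma_0$ lifts as a reducible curve, and all the curves $e$ are rationally equivalent. So $Z$ contains a translate of $\AJ(\Phi)+\AJ(\Phi)$. By Proposition~\ref{lines}, this sum is irreducible and supports a cycle numerically equivalent to a positive multiple of $\theta^6$. Intersecting with powers of an ample class on $A$ gives the assertion.

(c) \emph{A theta divisor $\Theta$ of $J_k$ is singular along $Z$, and its quadratic term at a general point is a multiple, possibly zero, of $q_\Gamma$.} This follows from Theorem~\ref{voisin} and Proposition~\ref{reduction} by specialization, after a finite extension of $K$.

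Suppose $J_k=\prod J(C_i)$, with $C_i$ of genus $\gamma_i$. By Lemma~\ref{kempf}, the multiple in (c) is zero. Let $Z_i$ be the image of $Z$ in $J(C_i)$, and let $m_i$ be the multiplicity of the corresponding theta divisor along $Z_i$. Then, $\sum m_i\ge3$. If $m_i>0$, property (b) and Lemma~\ref{kempf} give
$$4\le\dim Z_i\le\gamma_i+1-2m_i.$$
Since $\sum\gamma_i=10$, only one $m_i$ is positive, say $m_1$, and we have $m_1=3$ and $\gamma_1\ge9$. Moreover,
$$5=\dim Z\le\dim Z_1+10-\gamma_1\le5.$$
So $C_1$ is hyperelliptic, and $Z$ is a translate of the product of $W_n$, where $n=\gamma_1-5\ge4$, with the remaining factor, if any. The tangent space of $W_n$ at a general divisor determines, and is determined by, the image of the divisor under the hyperelliptic map. Thus, a general fiber of the Gauss map of $Z$ consists of exactly $2^n\ge16$ points.

We compare this with (a). Fix $\Lambda=\Lambda_\Gamma$ for a general $\Gamma$. The curves with the same $\Lambda$ correspond to an open set of pairs consisting of a non-degenerate $q\in\Sym^2\Lambda$ with image $G$ and a plane on the quadric $q=0$. The possible $q$ form an open subset of an affine space. The Gauss fiber is finite, and the fibers of $\AJ$ near $\Gamma$ have dimension $3$, so this affine space is a point. The curves then form two rational families, and the Gauss fiber has at most two points. This is a contradiction.
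\end{proof}

\section{Theta divisors in a Lefschetz pencil}\label{s4}

In this section, the base field is $\bbC$. Let $\cV\to\bbP^1$ be the total space of a Lefschetz pencil of Fano threefolds $V_t$ on a smooth projective fourfold $M$ with $H_3(M,\bbZ)=0$. Assume $H_3(V_t,\bbZ)\ne0$. The vanishing cycles generate this unimodular lattice and are conjugate up to sign, so they are primitive. Let $\delta$ be the number of singular fibers. Let $\cE$ be the canonical extension to $\bbP^1$ of the bundle with fibers $H^1(V_t,\Omega^2)$, and let $\lambda=\deg\cE$.

We say that a theta divisor is \emph{$n$-symmetric} if it is invariant under $z\mapsto n-z$. Such divisors form a torsor under the group of $2$-torsion points.

\begin{proposition}\label{pencil}
Let $\nu$ be a linear combination of surfaces in $\cV$ that dominate $\bbP^1$ and avoid the nodes of the fibers. Assume that $\nu_t=\nu|_{V_t}$ is homologous to zero on a smooth fiber, and that
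\begin{equation}\label{char}
\nu\cdot y\equiv y\cdot y\pmod2
\end{equation}
for every $y\in H^4(\cV,\bbZ)$ that vanishes on a smooth fiber. Put $n_t=\AJ(\nu_t)$.

Then, over the smooth locus of the pencil, there is a unique family of $n_t$-symmetric theta divisors $\Theta_t$. If a general $\Theta_t$ has multiplicity $m$ at the origin, the Taylor terms of order $m$ extend to a non-zero section of
$$\cO_{\bbP^1}(d)\otimes\Sym^m\cE,\qquad d=\tfrac18(\nu^2+4\lambda-\delta).$$
\end{proposition}

\begin{proof}
Fix a general fiber $V$ and a distinguished system of thimbles $\Delta_i$ disjoint from $\nu$, with vanishing cycles $v_i$ in $V$. Symmetric theta divisors $\Theta_\kappa$ correspond to quadratic refinements $\kappa$ of the intersection form on $H_3(V,\bbZ/2)$. Fix $\kappa$. The $n$-symmetric divisors are the $\Theta_\kappa+\frac12\int_c$, where $c$ is a $3$-chain with boundary $\nu|_V$.

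By the Picard--Lefschetz formula, the $i$-th monodromy adds $\pm(c\cdot v_i)v_i$ to $c$ and adds $(\kappa(v_i)+1)(v_i\cdot{-})$ to $\kappa$. So the divisor is invariant if and only if
\begin{equation}\label{parity}
c\cdot v_i+\kappa(v_i)\equiv1\pmod2\quad\text{for all }i.
\end{equation}
There is at most one such divisor, since the $v_i$ generate $H_3(V,\bbZ)$. For the same reason, every relation modulo $2$ between the $v_i$ lifts to a relation $\sum m_iv_i=0$ over $\bbZ$. To solve \eqref{parity} by adding a cycle to $c$, we must check that it is consistent with each such relation.

Close up $\sum m_i\Delta_i$ to a cycle $y$ by a $4$-chain in $V$. Computing linking numbers, and using the Seifert form of the thimbles, we get, modulo $2$,
$$\nu\cdot y\equiv\sum m_i\,c\cdot v_i,\qquad y\cdot y\equiv\sum m_i^2+\sum_{i<j}m_im_j\,v_i\cdot v_j.$$
Since $\kappa(\sum m_iv_i)=0$, the last expression is congruent to $\sum m_i(1+\kappa(v_i))$. Thus, \eqref{char} is the required consistency condition.

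Let $L$ be the restriction of $\cO(\Theta)$ to the zero section. The leading Taylor term is a section of $L\otimes\Sym^m\cE$. We give $\cO(\Theta)$ the translate of the usual metric
$$\|\theta\|=(\det Y)^{1/4}\exp(-\pi\,{}^t\!yY^{-1}y)\,|\theta(z;\tau)|,\qquad Y=\operatorname{Im}\tau,\quad y=\operatorname{Im}z.$$
The Chern form of $L$ is $\frac14n^*\omega+\frac12c_1(\cE)$, where $\omega$ is the flat $2$-form of the polarization. The flat derivative of $n$ is a square integrable form representing the class of $\nu$ in $H^1(\bbP^1,j_*R^3)$, where $R^3$ is the local system of the $H^3(V_t,\mathbb R)$ and $j$ is the inclusion of the smooth locus. Such forms compute the cup product \cite{Zu}. Hence, $\int n^*\omega=\frac12\nu^2$, and the Chern form of $L$ has integral $\frac18\nu^2+\frac12\lambda$.

Let $t$ be a local coordinate at a critical value, and complete the vanishing cycle to a symplectic basis. Then, $\tau_{11}-\frac1{2\pi i}\log t$ and the other periods are holomorphic at $t=0$. By \eqref{parity}, the divisor $\Theta_t$ has an equation $\theta(z+b(t);\tau)=0$, where $b(t)-(\frac12\tau_{11},0,\dots,0)$ is holomorphic. The term of index $r$ of this theta series has order $\frac12(r_1^2+r_1)\ge0$ in $t$. So the series is holomorphic at $t=0$. We use it to extend $L$; the $dz_i$ form a frame of $\cE$. The resulting frame of $L$ has norm $|t|^{1/8}$, up to logarithmic factors. Each singular fiber therefore contributes $-\frac18$ to the degree.
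\end{proof}

\section{Quadrics through a Gushel--Mukai threefold}\label{s5}

In this section, the base field is any algebraically closed field. Let $\dim A=5$, let $E\subset\bigwedge^2A$ have dimension $8$, and let $V$ be a smooth threefold cut out by a quadric in
$$M=\Gr(2,A)\cap\bbP(E).$$
Every non-zero alternating form in $E^\perp$ has rank $4$. Indeed, a form of rank $2$ defines a hyperplane section that is singular along a plane, and this plane would meet $V$. Hence, $M$ is smooth. Let $H=-K_V$ be the hyperplane class. We have $b_2(V)=1$ and $H^3=10$, so $V$ contains no plane.

The homogeneous coordinate ring of $M$ is Gorenstein, and its quotient by five general linear forms has Hilbert function $(1,3,1)$. Therefore,
\begin{equation}\label{generate}
\text{six general linear forms generate }H^0(M,\cO(2)).
\end{equation}
Taking differentials, we see that a general quadric section of $M$ has an equation \eqref{fg}.

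\begin{lemma}\label{inject}
The map $\partial\colon E^\vee\to H^1(V,\Omega_V^2)$ is injective.
\end{lemma}

\begin{proof}
It suffices to show that $H^0(V,T(-1))=0$, where $T$ is the tangent bundle of $\Gr(2,A)$. By the Koszul resolution, it is enough to know that $T(-j)$ is acyclic for $1\le j\le4$ and that $H^3(T(-5))=0$. The last group is dual to $H^3(\Omega^1)=0$.

The bundle $T(-j)$ is the direct image of the line bundle on the flag variety with shifted weight $(5-j,3-j,2,1,-1)$. In any characteristic, two equal adjacent entries imply acyclicity, and exchanging adjacent entries that differ by $1$ or $2$ only shifts the cohomology \cite[II.5.4]{Ja}. For $1\le j\le4$, at most two such exchanges produce equal adjacent entries.
\end{proof}

\begin{proposition}\label{rank6}
The threefold $V$ is cut out in $M$ by a quadric of rank $5$ or $6$ in $\bbP(E)$. In particular, it has an equation \eqref{fg}.
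\end{proposition}

\begin{proof}
The vertex of a quadric of rank at most $4$ meets $M$, so such a quadric does not cut out a smooth threefold. Suppose there is no quadric of rank at most $6$ cutting out $V$.

The quadrics through $V$ form a $\bbP^5$. It is spanned by an equation $q$ of $V$ and by the hyperplane $\bbP(A)$ of Pl\"ucker quadrics $P_v$, where $P_v$ is the Pfaffian on $\bigwedge^2(A/v)$. Let $\Sigma\subset\bbP(A)$ be the curve of kernels of the forms in $E^\perp$, and put $K_v=E\cap(v\wedge A)$. If $v\notin\Sigma$, then $\dim K_v=2$, and $P_v$ is non-degenerate on $E/K_v$. If $v\in\Sigma$, then $\dim K_v=3$.

Deform $q$ to a generic quadric. Quadrics of rank at most $6$ have codimension $3$. So, by \eqref{generate}, those cutting out the generic threefold form a family of dimension at least $2$. Its specialization contains an irreducible surface $Y$, and by our assumption, $Y\subset\bbP(A)$.

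We claim that the line $\ell_v=\bbP(K_v)$ lies on $V$ for $v\in Y\setminus\Sigma$. Over some discrete valuation ring, $P_v$ lifts to a form $P_{v'}+tq'$ with a vertex of dimension $2$, where $q'$ lifts $q$ and $t\ne0$ lies in the maximal ideal. The vertex specializes to $K_v$. For an integral vector $u$ in the vertex, the vanishing of the polar form gives $u\in K_{v'}+tE$. Hence, $t^2$ divides $P_{v'}(u)=-tq'(u)$, and the claim follows.

Let $\cU$ be the tautological subbundle, and let $P=\{(x,v):x\in V,\ v\in\bbP(\cU_x)\}$. Let $\rho\colon P\to\bbP(A)$ be the projection, and put $\xi=\rho^*\cO(1)$. We have
$$K_P=-2\xi,\qquad \xi^4=2,\qquad \xi^3H=6.$$
The lines $\ell_v\times\{v\}$ sweep an irreducible divisor $\Xi\subset P$, generically a $\bbP^1$-bundle over $Y$. By adjunction, $\Xi\cdot\ell_v=-2$. Since also $\Xi\cdot\xi^3=0$, we find $\Xi\equiv6\xi-2H$.

On the other hand, $\rho$ is generically \'etale. Indeed, $V$ contains no plane, so $\bbP(\cU_x)$ misses $\Sigma$ for a general $x\in V$. Evaluation of $T_xM\subset\Hom(\cU_x,A/\cU_x)$ then gives an exact sequence on $\bbP(\cU_x)$
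$$0\longrightarrow\cO(-3)\longrightarrow T_xM\otimes\cO\longrightarrow\cO(1)^3\longrightarrow0.$$
Its dual gives $(T_xM)^\vee\cong H^0(\cO(3))$. So the kernel at a general $v$ does not lie in the hyperplane $T_xV$, and $d\rho$ is invertible at $(x,v)$.

The ramification divisor of $\rho$ has class $3\xi$ and contains $\Xi$. Comparing degrees on a general fiber of $P\to V$, we get $6\le3$, a contradiction.
\end{proof}

\section{Gushel--Mukai threefolds: $p=0$}\label{s6}

Fix a smooth $M$ over $W$. Let $\cP$ be the open subscheme of $(E^\vee)^6$ consisting of the $(f,g)$ for which $q=\sum f_ig_i$ cuts out a smooth threefold $V$. The six forms map $V$ to the quadric $\sum x_iy_i=0$. Let $\Gamma$ be the pull-back of the class of the plane $x=0$. For general $f$, it is the elliptic quintic $M\cap\{f=0\}$.

Over $\bbC$, the Schubert classes $\sigma_2,\sigma_{11}$ form a basis of $H^4(M,\bbZ)$, with
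$$\sigma_2^2=2,\qquad\sigma_2\sigma_{11}=\sigma_{11}^2=1,\qquad H^2=\sigma_2+\sigma_{11}.$$
Put $\alpha=4\sigma_{11}-\sigma_2$. Then, $\alpha^2=10$, and $\alpha|_V$ has degree $10$. Thus,
$$n=\AJ(2\Gamma-\alpha|_V)$$
is a section of the family of intermediate Jacobians over $\cP_K$. The group $\mathrm{SO}_6$ acts on $\cP$, and it preserves $V$, $q$, and $n$. By Lemma~\ref{inject}, the tangent space $T$ of the intermediate Jacobian surjects onto $E$. We regard $q$ as a quadratic form on $T$.

\begin{proposition}\label{complex}
There is a unique family $\Theta$ of $n$-symmetric theta divisors over $\cP_K$. Each of them is singular at the origin, with quadratic term $cq$. Here, $c$ is a section of a line bundle on $\cP_K$ that vanishes either everywhere or nowhere.
\end{proposition}

\begin{proof}
Fix a general $f$, and let $g=g_t$ move in a general pencil. The quadrics $q_t$ define a Lefschetz pencil on $M$. Indeed, the linear system is very ample on the blow-up of $M$ along $\Gamma$. Also, the vectors $g_0(x),g_\infty(x)\in\bbC^3$ are independent for all $x\in\Gamma$, so the base surface $S$ and all members are smooth along $\Gamma$.

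We have $K_S=H$, $K_S^2=20$, $p_g(S)=8$, and $e(S)=88$. Since $e(M)=6$ and $e(V)=-16$, we get $\delta=6+88+32=126$.

The total space $\cV$ is the blow-up of $M$ along $S$. By the Hodge decomposition of \cite{Zu},
$$H^0(\cE(-2))=H^{3,1}(\cV)=H^0(K_S)=E^\vee,$$
and $H^1(\cE(-2))=0$ since there are no invariant cycles. The normal sequence of $\cV\subset M\times\bbP^1$ shows that these sections restrict to $\partial(E^\vee)$ on a smooth fiber. So they are generically independent, and
\begin{equation}\label{split}
\cE\cong(E^\vee\otimes\cO(2))\oplus\cO(1)^2,\qquad\lambda=18.
\end{equation}

Take $\nu=2(\Gamma\times\bbP^1)-\alpha$, with $\alpha$ represented by general Schubert cycles. We have $H^4(\cV,\bbZ)=H^4(M,\bbZ)\oplus H^2(S,\bbZ)$, with the form negated on the second summand. Since $\Gamma^2=-5$ on $S$, we get $\nu^2=30$. If $y=(\beta,\gamma)$ vanishes on a fiber, then $\gamma\cdot H$ is even, and so is $\gamma^2$. Hence,
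$$y^2\equiv\beta^2\equiv\beta\cdot\sigma_2\equiv\nu\cdot y\pmod 2.$$
Proposition~\ref{pencil} applies, with
$$d=\tfrac18(30+72-126)=-3.$$

The $n$-symmetric divisors form a finite \'etale cover of $\cP_\bbC$. By the Zariski--Lefschetz theorem, its monodromy group over the pencil equals that over the whole fiber $\{f=\text{const}\}$. This is a normal subgroup of the full monodromy group, so its unique fixed point is fixed by the full group. This gives $\Theta$. By uniqueness, it is defined over $K$ and is invariant under $\mathrm{SO}_6$.

The bundles $\cO(-3)$ and $\cE(-3)$ have no sections, so $\Theta$ is singular at the origin. Suppose its quadratic term $h$ is not identically zero. Let $T'=\ker(T\to E)$. By \eqref{split}, along the pencil we can write
$$h(u,a)=h_t(u)+B(u,a),\qquad u\in E,\ a\in T',$$
where $h_t$ is linear in $t$ and $B$ is a constant bilinear form.

Put $\Lambda=\la f_i,g_i\ra$. By \eqref{generate}, $H^1(N_{\Gamma/V})=0$ at a general point of $\cP_\bbC$, and the deformations of $\Gamma$ in $V$ are again linear sections of $M$. When $\Gamma$ moves in a fixed $V$, the divisor $\Theta$ is translated by $\AJ(\Gamma)$ and stays singular at the origin. Hence, the radical of $h$ contains the image of $d\AJ$. By Lemma~\ref{conormal}, this image projects onto $\Lambda^\perp\subset E$.

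It follows that $B(u,\cdot)=0$ for $u\in\Lambda_t^\perp$. As $t$ varies, these subspaces span $\la f\ra^\perp$. So the map $T'\to E^\vee$ defined by $h$ has image in $\la f\ra$. This map does not change under $\mathrm{SO}_6$, while the translates of $\la f\ra$ have zero intersection. Thus, $B=0$ and $h_t\in\Sym^2\Lambda_t$.

The spaces $\Lambda_t/\la f\ra$ form the bundle $\cO(-1)^3$, and $\cO(1)\otimes\Sym^2(\cO(-1)^3)$ has no sections. Hence, $h$ vanishes on $\la f\ra^\perp$. The $\mathrm{SO}_6$-translates of this subspace sweep the quadric $q=0$, so $h=cq$.

Both $h_t$ and $q_t$ are linear in $t$, so $c$ has no zero on a general pencil. A component of its zero divisor would therefore have an equation involving $f$ only. It would be invariant under $\mathrm{SO}_6$, which is impossible because of the subgroup $(f,g)\mapsto(sf,s^{-1}g)$.
\end{proof}

\section{Gushel--Mukai threefolds: $p>0$}\label{s7}

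The family of intermediate Jacobians has good reduction at the generic point of $\cP_k$. By the purity theorem of Vasiu and Zink \cite{VZ}, an abelian scheme over an open subset of a smooth $W$-scheme extends across a closed subset of the special fiber that has codimension at least $2$ in the total space. This holds for all $p$. So we get a principally polarized abelian scheme $J$ over $\cP$. The closure of $\Theta$ is a Cartier divisor defining the polarization, and hence a relative theta divisor.

By Proposition~\ref{reduction} and Lemma~\ref{inject}, applied to all $W$-points, $E^\vee\otimes\cO_\cP$ is a subbundle of the bundle of invariant $1$-forms of $J$. So $c$ extends to a section of a line bundle on $\cP$.

\begin{proposition}\label{unit}
The section $c$ does not vanish identically on $\cP_k$.
\end{proposition}

\begin{proof}
Choose $f_i,g_i$ over $W$ with general reduction, and consider the family in $M$
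$$f_1g_1+\eps(f_2g_2+f_3g_3)=0.$$
For $\eps=0$, it is the union of two smooth hyperplane sections $V',V''$. They meet transversally along a quintic del Pezzo surface $D$. The total space has ordinary double points along the smooth curve
$$C=D\cap\{f_2g_2+f_3g_3=0\}$$
of genus $6$. The local equations $xy=\eps$ and $xy=\eps z$ show that the family is smooth over $W[[\eps]][1/\eps]$. So $(f_1,f_2,f_3;g_1,\eps g_2,\eps g_3)$ is a point of $\cP$ over this ring. We will show that $\Theta$ has multiplicity at most $2$ at the origin over $k((\eps))$.

By \eqref{generate}, $C_k$ is a general member of $|{-2K_D}|$. This system contains the union of the ten lines of $D_k$, a stable curve with rational components. Hence, $C_k$ is ordinary. It is a canonical curve cut out by quadrics, so it is neither hyperelliptic nor a plane quintic. Thus, it has no $g^2_5$, and its theta divisor has multiplicity at most $2$ everywhere.

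\emph{Step 1: the limit in characteristic $0$.} Blowing up a component gives a semistable model in which one of $V',V''$ is blown up along $C$. Both $V'$ and $V''$ have $H^2=\bbZ H$ and $H^3=0$. The Mayer--Vietoris and vanishing cycle sequences show that the graded pieces of the limit of $H^3(V,\bbZ)$ are, up to Tate twists,
$$H^2(D,\bbZ)/\bbZ H,\qquad H^1(C,\bbZ),\qquad N=H^\perp\subset H^2(D,\bbZ).$$
The logarithm of the monodromy is, up to sign, the natural map from the third piece to the first. So $J$ has semistable reduction at $\eps=0$, with abelian part $J(C)$. The character group of the toric part is $N$, and the monodromy pairing $(\ ,\ )$ is that of the root lattice $A_4$. The identification with $N$ is given by integration over the vanishing circle, so it changes sign if we exchange $V'$ and $V''$.

\emph{Step 2: extension over the closed point.} Choose an odd prime $\ell\ne p$, and let $R=W[[\eps^{1/\ell}]]$. By Abhyankar's lemma, the fundamental group of $W[[\eps]][1/\eps]$ is topologically generated by the monodromy around $\eps=0$. So $J$ has a level $\ell$ structure over $R[1/\eps]$. We get a rational map from $\Spec R$ to a projective toroidal compactification of $\mathcal A_{10,\ell}$ over $W$; see \cite[Chapters IV and V]{FC}. Resolve it by blowing up closed points.

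At every point of the total transform of $\eps=0$, the local monodromy on the $\ell$-adic Tate module is generated by a positive power of the monodromy of Step~1. Hence, the toric rank is $4$ at all these points, and the monodromy pairings of all components are positive multiples of $(\ ,\ )$. So the total transform maps into a single boundary stratum. This stratum is a torus torsor over an abelian scheme over $\mathcal A_{6,\ell}$.

The exceptional locus is a connected union of copies of $\bbP^1$, and its image in $\mathcal A_{6,\ell}$ contains the ordinary point $J(C_k)$. An abelian scheme over $\bbP^1_k$ has constant Tate modules, so its fibers are isogenous. If one fiber is ordinary, the Hasse invariant therefore has no zero, and the map to $\mathcal A_{6,\ell}$ is constant. A torus torsor over an abelian variety contains no complete rational curve. So the exceptional locus is contracted, and $J$ extends to a semi-abelian scheme over $R$. The abelian part of its closed fiber is $J(C_k)$.

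\emph{Step 3: the Fourier expansion.} By \cite[Chapter II, \S\S4--5]{FC}, an equation of $\Theta$ has an expansion $\sum_{y\in N}c_y\theta_y$ with respect to the torus. Here, $\theta_y$ generates the module of sections of a principally polarizing line bundle on the abelian part, and $c_y\ne0$ lies in the fraction field of $R$. The order of $c_y$ at a prime of height one is bounded below, and it is a quadratic function of $y$ whose quadratic part is half the monodromy pairing at this prime.

Away from $\eps=0$, the pairing is zero, so the order is constant. After rescaling, $c_y$ is therefore a unit times $\eps^{a(y)}$, where
$$a(y)=\tfrac12(y,y)-(s,y),\qquad s\in N\otimes\bbQ.$$
The class of $s$ modulo $N$ is well defined, and it can be computed in characteristic $0$. There, $J$ and $\Theta$ are defined over $K((\eps))$ and the reduction is already semistable, so $a$ takes integer values. Since $N$ is even, $s$ defines an element of $N^\vee/N$. The degree on $D$ identifies this group with $\bbZ/5$.

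\emph{Step 4: the class of $s$ is zero.} Inversion replaces $s$ by $-s$, and it replaces $\Theta$ by its translate by $-n$. Thus, up to a fixed sign, $2s$ is the class of $n$ in the group of components $N^\vee/N$ of the N\'eron model over $\bbC((\eps))$. This is a topological invariant. So $s\in\bbZ/5$ is constant on the connected set of all complex $(f,g)$ for which $V',V'',D,C$ are smooth.

Now, exchange $f_1$ with $g_1$ and $f_2$ with $g_2$. The family of threefolds stays the same. The curve $\Gamma$ is replaced by $\{g_1=g_2=f_3=0\}$, which comes from the same ruling. So $n$ and $\Theta$ stay the same, while $V'$ and $V''$ are exchanged. By Step~1, $s=-s$ in $\bbZ/5$, and hence $s\in N$.

It follows that $a(y)$ attains its minimum only at $y=s$. After division by $c_s$, the equation of $\Theta$ reduces on the closed fiber to the single term $\theta_s$. Its divisor is the pull-back of a theta divisor of $J(C_k)$, so it has multiplicity at most $2$ at the origin. By semicontinuity, the same holds over $k((\eps))$.
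\end{proof}

\begin{theorem}\label{GM}
Let $V$ be a smooth ordinary Gushel--Mukai threefold over $\bbC$ or over $k$. Let $J(V)$ be its intermediate Jacobian in the first case, and the reduction of that of a suitable lift in the second. Then, the theta divisor of $J(V)$ has a double point whose tangent cone has rank $5$ or $6$. In particular, $J(V)$ is not a product of Jacobians, and $V$ is irrational.
\end{theorem}

\begin{proof}
Over $k$, we take for $M$ a lift of the fourfold containing $V$. Over $\bbC$, any $M$ will do, since all pencils of alternating forms of constant rank $4$ on $A$ are equivalent. By Proposition~\ref{rank6}, $V$ comes from a point of $\cP$ at which $q$ has rank $5$ or $6$. Over $k$, we lift this point to $W$.

By Proposition~\ref{unit}, $c$ is not identically zero. By Proposition~\ref{complex}, its zero divisor is then contained in $\cP_k$. Since $\cP_k$ is irreducible, Proposition~\ref{unit} shows that this divisor is empty. So the tangent cone of $\Theta$ at the origin is $q=0$ at every point of $\cP$. We conclude by Lemma~\ref{kempf} and Proposition~\ref{reduction}, or by \cite{CG} over $\bbC$.
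\end{proof}

Theorems~\ref{solid} and~\ref{GM} prove Theorem~\ref{main}. Our argument does not cover the following cases.

\begin{question}
Are all smooth special Gushel--Mukai threefolds, double Veronese cones, and intersections of a quadric and a cubic in $\bbP^5$ irrational in every characteristic?
\end{question}

\end{document}
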